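\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ov}{\overline}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\var}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

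\begin{document}

\title[Localization of orthonormal bases]
{Localization of orthonormal bases in Berezin-Toeplitz quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how well an orthonormal basis of holomorphic sections of $L^p$
can be localized on a compact K\"ahler manifold. Coherent states have
variance of order $1/p$. We prove that the least mean variance of an
orthonormal basis has the exact order $(\log p)/p$. This is also the order of
the squared normalized Hilbert-Schmidt distance from the Berezin-Toeplitz
operators of an embedding to commuting operators. As an application, we
obtain the optimal rate $\sqrt{\delta\log(1/\delta)}$ for approximating
almost commuting matrices by commuting ones in this norm.
\end{abstract}

\maketitle
\setcounter{section}{-1}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

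The Berezin-Toeplitz operators of two functions commute up to an error of
order $\hbar$ \cite{BMS}, and Ma and Marinescu \cite{MM12} computed the first
terms of their product. Such expansions do not say how far these operators
are from operators which commute exactly. That question goes back to von
Neumann \cite{vN}. He proposed to define macroscopic observables by rounding
position and momentum to commuting operators, that is, by choosing an
orthonormal basis of states, each concentrated in a cell of size
$\sqrt\hbar$ in phase space. We find the true cost of this rounding on every
compact K\"ahler manifold. It is not a power of $\hbar$: the mean square
error has the order $\hbar\log(1/\hbar)$.

We keep the conventions of \cite{MM12}. Thus $(X,\omega,J)$ is a compact
connected K\"ahler manifold of complex dimension $n\geqslant1$, with metric
$\omega(\cdot,J\cdot)$, distance $\dist$ and volume form $dv_X=\omega^n/n!$.
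The bundles $L$ and $E$ are holomorphic and Hermitian, $L$ has rank one, and
$\omega=\frac{\sqrt{-1}}{2\pi}R^L$. Put
\[
H_p=H^0(X,L^p\otimes E),\qquad d_p=\dim H_p,\qquad \hbar=1/p .
\]
Let $P_p$ be the $L^2$-orthogonal projection onto $H_p$. We regard the
Berezin-Toeplitz operator $T_{f,p}=P_pfP_p$ of a function $f$ as an
endomorphism of $H_p$. We write $\|A\|$ for the operator norm and
$\|A\|_{\HS}$ for the Hilbert-Schmidt norm. On a space of dimension $d$ we
set $\|A\|_2=d^{-1/2}\|A\|_{\HS}$.

Let $F=(f_1,\dots,f_N):X\to\R^N$ be smooth. The variance of $F$ in a state
$s\in H_p$ of norm one is
\[
\Var_F(s)=\min_{z\in\R^N}\int_X|F(x)-z|^2\,|s(x)|^2\,dv_X(x).
\]
The two quantities we study are
\begin{equation}\label{e0.1}
V_p(F)=\min_{\{s_j\}}\frac1{d_p}\sum_{j=1}^{d_p}\Var_F(s_j),\qquad
\Delta_p(F)=\min_{\{D_a\}}\sum_{a=1}^N\|T_{f_a,p}-D_a\|_2^2 .
\end{equation}
The first minimum is over all orthonormal bases of $H_p$, and the second over
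all $N$-tuples of commuting self-adjoint operators on $H_p$. Finally, set
\[
\lambda(F)=\min_{v\in TX,\,|v|=1}|dF(v)|,\qquad
e(F)=\frac1{\Vol(X)}\int_X\sum_{a=1}^N|df_a|^2\,dv_X .
\]

\begin{thm}\label{t0.1}
If $F$ is an embedding, then $V_p(F)-\Delta_p(F)=O(1/p)$, and
\begin{equation}\label{e0.2}
\frac{n\,\lambda(F)^2}{30\pi}\leqslant
\liminf_{p\to\infty}\frac{p\,V_p(F)}{\log p}\leqslant
\limsup_{p\to\infty}\frac{p\,V_p(F)}{\log p}\leqslant\frac{e(F)}{2\pi}\,.
\end{equation}
If $F$ is isometric, the two bounds are $\frac1{30}\cdot\frac n\pi$ and
$\frac n\pi$.
\end{thm}

For isometric $F$, a coherent state has variance asymptotic to $n/(\pi p)$.
So orthogonality multiplies the variance by $\log p$, up to a factor between
$1/30$ and $1$, whatever the manifold and its dimension. The next result
shows that every scale between $p^{-1/2}$ and $1$ contributes to this
logarithm.

\begin{thm}\label{t0.2}
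There is $c_n>0$ depending only on $n$, and there are $r_0,p_0>0$, with the
following property. For $p\geqslant p_0$, for every orthonormal basis
$\{s_j\}$ of $H_p$, all points $x_1,\dots,x_{d_p}\in X$ and all
$r\in[p^{-1/2},r_0]$,
\begin{equation}\label{e0.3}
\frac1{d_p}\sum_{j=1}^{d_p}\int_{\dist(x,x_j)\geqslant r}|s_j(x)|^2\,dv_X(x)
\geqslant\frac{c_n}{p\,r^2}\,.
\end{equation}
\end{thm}

The exponent $2$ is critical in every dimension. We write $a_p\asymp b_p$ if
$a_p/b_p$ stays between two positive constants for large $p$.

\begin{cor}\label{c0.3}
As the minimum runs over all orthonormal bases $\{s_j\}$ of $H_p$ and all
points $x_j\in X$, we have
\[
\min\ \frac1{d_p}\sum_{j}\int_X\dist(x,x_j)^t\,|s_j(x)|^2\,dv_X(x)\asymp
\begin{cases}p^{-t/2},&0<t<2,\\ (\log p)/p,&t=2.\end{cases}
\]
\end{cor}

The upper bounds come from a statement which involves no geometry. Let
$(Y,\nu)$ be a $\sigma$-finite measure space and let
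$F=(f_1,\dots,f_N):Y\to\R^N$ be bounded and measurable. For a finite
dimensional subspace $H\subset L^2(Y,\nu)$ with orthogonal projection $P$,
define the \emph{noise}
\begin{equation}\label{e0.4}
\cN(H)=\sum_{a=1}^N\|(\Id-P)f_aP\|_{\HS}^2 .
\end{equation}
It is the sum of the traces of the noise operators of \cite{Po}, and also the
gauge invariant part of the spread functional of \cite{MV}.

\begin{thm}\label{t0.4}
Let $d=\dim H$ and let $\varphi:[0,\infty)\to[0,\infty)$ be concave and
nondecreasing. There exist an orthonormal basis $s_1,\dots,s_d$ of $H$ and
points $y_1,\dots,y_d\in Y$ such that
\begin{equation}\label{e0.5}
\sum_{j=1}^d\int_Y\varphi\big(|F-F(y_j)|^2\big)\,|s_j|^2\,d\nu
\leqslant\sum_{k=1}^d\varphi\Big(\frac{2\cN(H)}{k}\Big).
\end{equation}
\end{thm}

For $\varphi(t)=t$, the total variance is at most $2(1+\log d)$ times the
noise. Theorem \ref{t0.1} shows that a logarithm is unavoidable. The two
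theorems together settle the matrix form of von Neumann's question in the
norm $\|\cdot\|_2$.

\begin{thm}\label{t0.5}
{\rm(i)} Let $A_1,\dots,A_N$ be self-adjoint matrices of any size, with
$\|A_a\|\leqslant1$ and $\|[A_a,A_b]\|_2\leqslant\delta$ for some $\delta>0$.
Then there are commuting self-adjoint matrices $D_a$ with
$\|D_a\|\leqslant1$ and
\begin{equation}\label{e0.6}
\sum_{a=1}^N\|A_a-D_a\|_2^2\leqslant
12N^2\delta\Big(1+\log^+\frac1{N\delta}\Big).
\end{equation}
The same holds with unitary matrices $A_a,D_a$, and $192$ in place of $12$.

{\rm(ii)} There is $c>0$ such that for every small $\delta>0$ there are three
self-adjoint contractions with $\|[A_a,A_b]\|\leqslant\delta$ and
\[
\sum_a\|A_a-D_a\|_2^2\geqslant c\,\delta\log(1/\delta)
\]
for all commuting self-adjoint $D_a$. The same holds for two unitary matrices
$A_a$ and all commuting unitary $D_a$.
\end{thm}

On the phase plane, the theorem of Balian \cite{Ba} and Low \cite{Lo} says
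that an orthonormal basis made of the lattice translates of one state has
infinite variance. The lattice structure matters there, since Bourgain
\cite{Bo} constructed an orthonormal basis of $L^2(\R)$ with uniformly
bounded variances. Theorem \ref{t0.1} shows that his phenomenon has no
analogue on a compact phase space. The closest earlier results are those of
Nitzan and Olsen, who proved tail estimates \cite{NO13} and a sharp
logarithmic law in finite dimensions \cite{NO19}. These concern bases of
lattice translates, and rest on the Zak transform.

For periodic Chern insulators, the divergence of the second moment was
predicted by Thouless \cite{Th} and proved by Monaco, Panati, Pisante and
Teufel \cite{MPPT}. Without periodicity, obstructions to localization are
known under stronger decay assumptions \cite{HL,LS,LT,MMP}. On K\"ahler
manifolds, Shiffman \cite{Sh} and Marzo and Ortega-Cerd\`a \cite{MO}
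constructed localized orthonormal systems, the latter of cardinality
$(1-\var)d_p$. Their aim was the opposite problem of uniformly bounded bases,
recently solved for projective spaces in \cite{GFR}. To our knowledge, for
arbitrary bases the order $(\log p)/p$ is new even on $\C\mathbb P^1$.

In the operator norm, almost commuting unitaries need not be close to
commuting ones \cite{Vo}. Two self-adjoint matrices always are, at the rate
$\sqrt\delta$, by Kachkovskiy and Safarov \cite{KS}. In particular
$\Delta_p(F)=O(1/p)$ when $N=2$, so some hypothesis on $F$ is needed in
Theorem \ref{t0.1}. In the norm $\|\cdot\|_2$, quantitative results were given
by Glebsky \cite{Gl} and by Filonov and Kachkovskiy \cite{FK}. The latter
obtained the rate $\delta^{1/4}$ for pairs, with exponents tending to zero as
$N$ grows. Theorem \ref{t0.5} gives the rate $\sqrt{\delta\log(1/\delta)}$
for every $N$, and shows it to be optimal for $N\geqslant3$ self-adjoint or
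$N\geqslant2$ unitary matrices.

Our proofs borrow three ideas. The basis in Theorem \ref{t0.4} comes from the
sampling algorithm of Hough, Krishnapur, Peres and Vir\'ag \cite{HKPV} for
determinantal processes, here the process studied by Berman \cite{Be}; a
deterministic version is used to compute localized orbitals in \cite{DLY}.
The point we add is that the noise does not grow on average along the
algorithm. For the lower bounds we twist by a bundle of small curvature and
compare two indices, an idea which goes back to Gromov and Lawson \cite{GL}
and underlies the Bott index of \cite{HL}. We use all the bundles $L^{-m}$,
one for each scale $m^{-1/2}$. Finally, Theorem \ref{t0.5} uses Gaussian
joint measurements in the manner of Arthurs and Kelly \cite{AK}.

\begin{rem}
We do not determine the best constant in \eqref{e0.2}, nor do we prove that
the limit exists. Also, our upper bounds concern the mean over the basis. We
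do not know whether each single $s_j$ can have variance $O((\log p)/p)$.
\end{rem}

The plan is as follows. Section \ref{s1} proves Theorem \ref{t0.4}.
Section \ref{s2} collects the asymptotic results we need and computes the
noise of $H_p$. Section \ref{s3} compares $H_p$ with $H_{p-m}$ and gives the
lower bound with an explicit constant. Section \ref{s4} proves Theorem
\ref{t0.2}, and Section \ref{s5} proves Theorem \ref{t0.1} and Corollary
\ref{c0.3}. Section \ref{s6} treats almost commuting matrices.

Inner products are linear in the first variable, and
$\log^+=\max(\log,0)$. The letter $C$ denotes constants which do not depend
on $p$, on $m$ or on the basis.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Orthogonalization with random centres}\label{s1}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $H\subset L^2(Y,\nu)$ have dimension $k\geqslant1$, and fix functions
$u_1,\dots,u_k$ forming an orthonormal basis. Put
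$\rho(y)=\sum_i|u_i(y)|^2$. For $\rho(y)>0$ set
\[
s_y=\rho(y)^{-1/2}\sum_i\ov{u_i(y)}\,u_i,\qquad
H^y=\{u\in H:\langle u,s_y\rangle=0\}.
\]
Then $\|s_y\|=1$. We denote by $\E$ the expectation in $y$ for the
probability measure $k^{-1}\rho\,\nu$. For a bounded real function $g$, let
$T_g\in\End(H)$ be the compression of multiplication by $g$. Expanding in the
basis $u_i$, we get for every $A\in\End(H)$
\begin{equation}\label{e1.1}
\E\big[g(y)\langle As_y,s_y\rangle\big]
=\frac1k\sum_{i,l}\langle Au_i,u_l\rangle\langle T_gu_l,u_i\rangle
=\frac1k\tr[T_gA].
\end{equation}

\begin{lemma}\label{l1.1}
We have
\begin{equation}\label{e1.2}
\E\int_Y|F-F(y)|^2|s_y|^2\,d\nu=\frac{2\cN(H)}k\,,\qquad
\E\,\cN(H^y)\leqslant\cN(H).
\end{equation}
\end{lemma}

\begin{proof}
Both assertions are additive in the components of $F$, so we may assume that
$F=f$ is real valued. Write $T=T_f$, $S=T_{f^2}$ and
$\mu(y)=\langle Ts_y,s_y\rangle$. Then $\cN(H)=\tr[S]-\tr[T^2]$. By
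\eqref{e1.1},
\begin{equation}\label{e1.3}
\E\langle Ss_y,s_y\rangle=\E\big[f(y)^2\big]=\frac{\tr[S]}k\,,\qquad
\E\langle T^2s_y,s_y\rangle=\E\big[f(y)\mu(y)\big]=\frac{\tr[T^2]}k\,.
\end{equation}
The integral in \eqref{e1.2} equals
$\langle Ss_y,s_y\rangle-2f(y)\mu(y)+f(y)^2$, which gives the first assertion.

The compression of $S$ to $H^y$ has trace $\tr[S]-\langle Ss_y,s_y\rangle$.
The square of the compression of $T$ has trace
$\tr[T^2]-2\langle T^2s_y,s_y\rangle+\mu(y)^2$. Hence
\[
\cN(H)-\cN(H^y)=\langle Ss_y,s_y\rangle-2\langle T^2s_y,s_y\rangle+\mu(y)^2 .
\]
By \eqref{e1.3}, the expectation of the right hand side is
$\E\big[(f(y)-\mu(y))^2\big]\geqslant0$.
\end{proof}

In probabilistic terms, $\cN(H)$ is the variance of a linear statistic of the
determinantal process of $H$, and the inequality in \eqref{e1.2} is the law
of total variance.

\begin{proof}[\textbf{Proof of Theorem \ref{t0.4}}]
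Put $\Psi_k(t)=\sum_{i=1}^k\varphi(2t/i)$, with $\Psi_0=0$. These functions
are concave and nondecreasing. We argue by induction on $k=\dim H$, the case
$k=0$ being empty. Jensen's inequality and Lemma \ref{l1.1} give
\begin{multline*}
\E\Big[\int_Y\varphi\big(|F-F(y)|^2\big)|s_y|^2\,d\nu
+\Psi_{k-1}\big(\cN(H^y)\big)\Big]\\
\leqslant\varphi\Big(\frac{2\cN(H)}k\Big)+\Psi_{k-1}\big(\cN(H)\big)
=\Psi_k\big(\cN(H)\big).
\end{multline*}
Choose $y$ for which the bracket is at most $\Psi_k(\cN(H))$. Take $s_k=s_y$
and $y_k=y$, and apply the induction hypothesis to $H^y$.
\end{proof}

\begin{cor}\label{c1.2}
Let $a,b>0$ be such that $2\cN(H)\leqslant a$ and $|F(x)-F(y)|^2\leqslant b$
for all $x,y\in Y$. Then there are an orthonormal basis $\{s_j\}$ of $H$ and
points $y_j$ with
\[
\sum_{j=1}^d\int_Y|F-F(y_j)|^2|s_j|^2\,d\nu\leqslant
a\Big(1+\log^+\frac{bd}a\Big).
\]
\end{cor}

\begin{proof}
Take $\varphi(t)=\min(t,b)$. The right hand side of \eqref{e0.5} is at most
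$\int_0^d\min(a/t,b)\,dt$.
\end{proof}

These results apply to sections of a Hermitian vector bundle of rank $\ell$
over $Y$. Indeed, a measurable orthonormal frame identifies such sections
with functions on $Y\times\{1,\dots,\ell\}$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The noise of the Berezin-Toeplitz quantization}\label{s2}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We state here the known results on which the remaining sections rely.

\smallskip\noindent
\textbf{\emph{Spectral gap.}}
By \cite[Th.\,1.5.5]{MM07}, the nonzero spectrum of $2\dbar^*\dbar$ on
sections of $L^k\otimes E$ lies in $[4\pi k-C,\infty)$. Hence there is $k_0$
such that for $k\geqslant k_0$ and all smooth sections $u$,
\begin{equation}\label{e2.1}
\|u-P_ku\|^2\leqslant k^{-1}\|\dbar u\|^2 .
\end{equation}

\noindent
\textbf{\emph{Dimensions.}}
By the theorems of Kodaira and Riemann-Roch-Hirzebruch, $d_p=h(p)$ for large
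$p$, where $h$ is a polynomial with leading term $\rank(E)\Vol(X)p^n$. We
integrate $h'$ over $[p-m,p]$ and use $t^{n-1}\geqslant p^{n-1}(1-nm/p)$ on
this interval. For large $p$ and $1\leqslant m\leqslant p/2$ we get
\begin{equation}\label{e2.2}
d_p-d_{p-m}\geqslant\Big(1-\frac{nm}p-\frac Cp\Big)\frac{nm}p\,d_p .
\end{equation}

\noindent
\textbf{\emph{Expansions.}}
Let $f,g$ be smooth functions on $X$. By \cite[Th.\,0.1,\,0.3]{MM12},
\begin{gather}
T_{f,p}(x,x)=f(x)\,p^n\Id_E+O(p^{n-1}),\label{e2.3}\\
T_{f,p}T_{g,p}=T_{fg,p}-\frac1{2\pi p}\,
T_{\langle\partial f,\dbar g\rangle,\,p}+O(p^{-2}).\label{e2.4}
\end{gather}
The first formula concerns the kernel on the diagonal and holds in every
$C^l$-norm. The second holds in the operator norm, and
$\langle\cdot,\cdot\rangle$ is there the $\C$-bilinear extension of the
metric.

\begin{lemma}\label{l2.1}
For every smooth $F:X\to\R^N$,
\begin{equation}\label{e2.5}
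V_p(F)-\Delta_p(F)=\frac{\cN(H_p)}{d_p}=\frac{e(F)}{4\pi p}+O(p^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\{s_j\}$ be an orthonormal basis, let
$z_j=(z_{j,1},\dots,z_{j,N})\in\R^N$, and define $D_as_j=z_{j,a}s_j$. Every
commuting self-adjoint tuple has this form. Splitting $(f_a-z_{j,a})s_j$ into
its components along $H_p$ and $H_p^\perp$, we obtain
\[
\sum_j\int_X|F-z_j|^2|s_j|^2\,dv_X
=\sum_a\|T_{f_a,p}-D_a\|_{\HS}^2+\cN(H_p).
\]
Minimizing gives the first equality. For real $f$ we have
$\langle\partial f,\dbar f\rangle=\frac12|df|^2$, so \eqref{e2.4} reads
$T_{f^2,p}-T_{f,p}^2=\frac1{4\pi p}T_{|df|^2,p}+O(p^{-2})$. We take the trace,
use \eqref{e2.3} and sum over $f=f_a$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Comparison of $H_p$ with $H_{p-m}$}\label{s3}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The idea of the lower bounds is the following. If a basis of $H_p$ were
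localized at a scale smaller than $m^{-1/2}$, we could multiply each of its
elements by a local frame of $L^{-m}$. This would produce $d_p$ almost
orthonormal and almost holomorphic sections of $L^{p-m}\otimes E$, and there
is room for only $d_{p-m}$ of them.

\subsection{Coherent states of level $m$}
Let $\phi_1,\dots,\phi_M$ be an orthonormal basis of $H^0(X,L^m)$ and
$\rho_m=\sum_i|\phi_i|^2$. By \eqref{e2.3} for $E=\C$ and $f=1$, we have
$\rho_m=m^n+O(m^{n-1})$ in $C^2(X)$. We take $m$ so large that $\rho_m>0$.
Let $\phi_i^*$ be the section of $L^{-m}$ which is metrically dual to
$\phi_i$. Define
\[
\Lambda_x:\C^M\to L_x^{-m},\qquad
\Lambda_xh=\rho_m(x)^{-1/2}\sum_ih_i\,\phi_i^*(x).
\]
Then $\Lambda_x\Lambda_x^*=\Id$, so $q_x=\Lambda_x^*\Lambda_x$ is an
orthogonal projection of rank one in $\C^M$. We put
$\psi_m(x,y)=\tr[q_xq_y]\in[0,1]$. The next lemma is a form of Tian's theorem
\cite{Ti}.

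\begin{lemma}\label{l3.1}
For large $m$, all $v\in TX$ and all $x,y\in X$,
\begin{equation}\label{e3.1}
|\nabla_v\Lambda|^2\leqslant(\pi m+C)|v|^2,\qquad
1-\psi_m(x,y)\leqslant(\pi m+C)\dist(x,y)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ be the $(1,0)$-part of $v$, so that
$R^L(\xi,\ov\xi)=2\pi|\xi|^2=\pi|v|^2$. Since $\phi_i$ is holomorphic,
$\nabla_v\phi_i=\nabla_\xi\phi_i$. Differentiating $\rho_m$ twice gives
\[
\sum_i|\nabla_v\phi_i|^2=\pi m|v|^2\rho_m+(\partial\dbar\rho_m)(\xi,\ov\xi).
\]
Every nonvanishing section $\Phi$ of a Hermitian bundle with unitary
connection satisfies $|\nabla_v(\Phi/|\Phi|)|\leqslant|\nabla_v\Phi|/|\Phi|$.
Taking $\Phi=(\phi_i)_i$, we get the first inequality.

Let $\gamma$ be a minimizing geodesic from $x$ to $y$, of unit speed, and let
$\tau$ be a parallel unit frame of $L^{-m}$ along $\gamma$. Then
$w(t)=\Lambda_{\gamma(t)}^*\tau(t)$ is a unit vector spanning the range of
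$q_{\gamma(t)}$, and $|w'|^2\leqslant\pi m+C$. Now $1-\psi_m(x,y)$ is the
squared distance from the endpoint of the curve $w$ to the line $\C w(0)$.
This gives the second inequality.
\end{proof}

\subsection{The estimate at one scale}
Let $\{s_j\}$ be an orthonormal basis of $H_p$ and let $x_j\in X$. Set
\[
\Theta_m=\sum_{j=1}^{d_p}\int_X\big(1-\psi_m(x,x_j)\big)^2|s_j(x)|^2\,dv_X(x).
\]
The square is essential. It makes the integrand vanish to fourth order at
$x_j$, so that the contributions of different $m$ can be added.

\begin{prop}\label{p3.2}
There are $m_0$ and $\var_0\in(0,\frac12]$ such that, for
$m_0\leqslant m\leqslant\var_0p$ and all choices of $s_j$ and $x_j$,
\begin{equation}\label{e3.2}
\Theta_m\geqslant\tfrac1{15}\,(d_p-d_{p-m}).
\end{equation}
\end{prop}

\begin{proof}
We may assume that $\ell=d_p-d_{p-m}$ is positive. Write $q_j=q_{x_j}$ and
$\psi_j=\psi_m(\cdot,x_j)$, and choose a unit vector $v_j$ in the range of
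$q_j$. Let $\{e_j\}$ be the standard basis of $\C^{d_p}$.

\smallskip\noindent\emph{Step 1: a subspace of dimension $\ell$.}
The map $W:\C^{d_p}\to H_p\otimes\C^M$, $We_j=s_j\otimes v_j$, is an isometry.
For $c\in\C^{d_p}$, $\Lambda Wc$ is a smooth section of $L^{p-m}\otimes E$.
As $Wc$ is holomorphic, Lemma \ref{l3.1} gives
$\|\dbar(\Lambda Wc)\|^2\leqslant2n(\pi m+C)\|c\|^2$. The kernel of
$P_{p-m}\Lambda W$ contains a subspace $K$ of dimension $\ell$. For $c\in K$,
\eqref{e2.1} yields
\[
\|\Lambda Wc\|^2\leqslant\frac{2n(\pi m+C)}{p-m}\|c\|^2
\leqslant\frac1{100}\|c\|^2,
\]
if $m_0$ is large and $\var_0$ is small. Define an operator $B$ on $\C^{d_p}$
by
\[
(Be_j)(x)=s_j(x)\otimes(\Id-q_x)v_j .
\]
Since $\|Bc\|^2=\|c\|^2-\|\Lambda Wc\|^2$, we obtain
\begin{equation}\label{e3.3}
\|B|_K\|_{\HS}\geqslant0.99\sqrt\ell .
\end{equation}

\noindent\emph{Step 2: use of orthogonality.}
Give $\End(\C^M)$ the Hilbert-Schmidt inner product, and define
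\[
Z:\C^{d_p}\to L^2\big(X,L^p\otimes E\otimes\End(\C^M)\big),\qquad
(Ze_j)(x)=s_j(x)\otimes(q_j-q_x).
\]
Then
\[
\langle Ze_j,Ze_l\rangle=\int_X\langle s_j,s_l\rangle
\big(\tr[q_jq_l]-\psi_j-\psi_l+1\big)\,dv_X .
\]
We may replace the constant $\tr[q_jq_l]$ by $1$: it equals $1$ if $j=l$, and
$s_j\perp s_l$ otherwise. Hence $Z^*Z=R+R^*$, where
$\langle Re_j,e_l\rangle=\langle(1-\psi_j)s_j,s_l\rangle$. By Bessel's
inequality $\|R\|_{\HS}^2\leqslant\Theta_m$, so
$\|Z^*Z\|_{\HS}\leqslant2\sqrt{\Theta_m}$. We split each singular value $\mu$
of $Z$ as $\min(\mu,\frac13)+\max(\mu-\frac13,0)$, and note that
$\mu-\frac13\leqslant\frac34\mu^2$. This gives
\begin{equation}\label{e3.4}
Z=Z_1+Z_2,\qquad\|Z_1\|\leqslant\tfrac13,\qquad
\|Z_2\|_{\HS}\leqslant\tfrac32\sqrt{\Theta_m}\,.
\end{equation}

\noindent\emph{Step 3: from $Z$ to $B$.}
For any operator $A$ with the same source and target as $Z$, put
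\[
\big((\cS A)e_j\big)(x)=(\Id-q_x)\,(Ae_j)(x)\,q_xv_j .
\]
The map $\Gamma_x:\End(\C^M)\otimes\C^M\to\C^M$,
$a\otimes h\mapsto(\Id-q_x)aq_xh$, is a contraction, because
$\|q_x\|_{\HS}=1$. We have $\cS A=\Gamma\circ(A\otimes\Id)\circ\iota$, where
$\iota e_j=e_j\otimes v_j$ is an isometry. Hence $\|\cS A\|\leqslant\|A\|$.
Moreover $\|(\cS A)e_j\|\leqslant\|Ae_j\|$ for each $j$, so
$\|\cS A\|_{\HS}\leqslant\|A\|_{\HS}$.

Next,
\[
(\Id-q_x)(q_j-q_x)q_xv_j=(\Id-q_x)q_jq_xv_j=\psi_j(x)(\Id-q_x)v_j .
\]
Thus $(B-\cS Z)e_j=(1-\psi_j)Be_j$. Since $|(\Id-q_x)v_j|\leqslant1$, it
follows that $\|B-\cS Z\|_{\HS}^2\leqslant\Theta_m$. We write
$B=\cS Z_1+\cS Z_2+(B-\cS Z)$ and restrict to $K$. By \eqref{e3.3} and
\eqref{e3.4},
\[
0.99\sqrt\ell\leqslant\tfrac13\sqrt\ell+\tfrac52\sqrt{\Theta_m}\,.
\]
Therefore $\sqrt{\Theta_m}\geqslant0.26\sqrt\ell$, and $0.26^2>1/15$.
\end{proof}

\subsection{Summation over the scales}

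\begin{prop}\label{p3.3}
For every $r_1>0$,
\[
\liminf_{p\to\infty}\ \frac p{\log p}\ \min_{\{s_j\},\{x_j\}}\ \frac1{d_p}
\sum_j\int_X\min\big(\dist(x,x_j),r_1\big)^2|s_j(x)|^2\,dv_X(x)
\geqslant\frac n{30\pi}\,.
\]
\end{prop}

\begin{proof}
Fix $\var\in(0,\var_0)$ with $\var<1/(2n)$, and put $\beta=(1+\var)\pi$.
Choose $m_1>m_0$ so large that $1/(m_1-1)\leqslant2\beta r_1^2$ and that the
constant in \eqref{e3.1} satisfies $\pi m+C\leqslant\beta m$ for
$m\geqslant m_1$. With $u=\dist(x,y)^2$, Lemma \ref{l3.1} gives
\[
\sum_{m\geqslant m_1}\frac{(1-\psi_m(x,y))^2}{m^2}\leqslant
\int_{m_1-1}^\infty\min\big(t^{-2},\beta^2u^2\big)\,dt
\leqslant2\beta\min(u,r_1^2).
\]
On the other hand, by Proposition \ref{p3.2} and \eqref{e2.2}, for large $p$
we have
\[
\sum_{m_1\leqslant m\leqslant\var p}\frac{\Theta_m}{m^2}\geqslant
(1-2n\var)\frac{n\,d_p}{15\,p}\sum_{m_1\leqslant m\leqslant\var p}\frac1m\,.
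\]
The last sum is $\log p+O(1)$. Hence the lower limit is at least
$(1-2n\var)n/(30\beta)$, and we let $\var\to0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The inverse square law}\label{s4}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove Theorem \ref{t0.2}. The quantity $\Theta_m$ also
sees the mass of $s_j$ near $x_j$. To remove this contribution, we replace
the coherent states by local frames and work with blocks of the basis. Set
\[
\kappa=2\cdot13^{2n},\qquad\eta=\frac1{8\kappa}\,,\qquad
\var=\frac1{720\kappa}\,.
\]
Let $p^{-1/2}\leqslant r\leqslant r_0$, where $r_0\leqslant\sqrt\var$ is small.
Put $m=\lfloor\var/r^2\rfloor$. Then
\begin{equation}\label{e4.1}
\frac\var{2r^2}\leqslant m\leqslant\frac\var{r^2}\leqslant\var p .
\end{equation}
We denote the left hand side of \eqref{e0.3} by $\mathfrak t$.

\smallskip\noindent
\textbf{\emph{The covering.}}
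Let $\{y_\alpha\}$ be a maximal set of points with mutual distances at least
$r$. The balls $B(y_\alpha,r)$ cover $X$. We call $\alpha,\beta$
\emph{neighbours} if $\dist(y_\alpha,y_\beta)<6r$. The balls $B(y_\beta,r/2)$
are disjoint. Comparing volumes, we see that each index has at most $\kappa$
neighbours, itself included, if $r_0$ is small. Choose smooth functions
$\chi_\alpha:X\to[0,1]$ supported in $B(y_\alpha,3r)$, equal to $1$ on
$B(y_\alpha,2r)$, with $|d\chi_\alpha|\leqslant2/r$.

\smallskip\noindent
\textbf{\emph{The frames.}}
Let $\tau_\alpha$ be a unit frame of $L$ on $B(y_\alpha,9r)$ which is parallel
along the geodesics from $y_\alpha$, and write
$\nabla^L\tau_\alpha=\theta_\alpha\tau_\alpha$. In normal coordinates $Z$, we
have $\theta_\alpha=\frac12R^L(Z,\cdot)+O(|Z|^2)$, uniformly in the centre
\cite[Lemma 1.2.4]{MM07}. So $|\theta_\alpha|\leqslant4\dist(\cdot,y_\alpha)$
if $r_0$ is small.

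If $\alpha,\beta$ are neighbours, then
$\tau_\beta=g_{\alpha\beta}\tau_\alpha$ on $B(y_\beta,3r)$. Here
$|g_{\alpha\beta}|=1$ and
$|dg_{\alpha\beta}|=|\theta_\beta-\theta_\alpha|\leqslant48r$. Consequently
\begin{equation}\label{e4.2}
\big|g_{\alpha\beta}^m-g_{\alpha\beta}^m(y_\beta)\big|
\leqslant144\,mr^2\leqslant144\,\var\qquad\text{on }B(y_\beta,3r).
\end{equation}

\noindent
\textbf{\emph{The blocks.}}
Assign to each $j$ an index $\alpha$ with $x_j\in B(y_\alpha,r)$, and let
$U_\alpha$ be the span of the $s_j$ assigned to $\alpha$. The spaces
$U_\alpha$ are mutually orthogonal, with sum $H_p$. On $U_\alpha$ consider
the Hermitian form
\[
Q_\alpha(u)=\int_{X\setminus B(y_\alpha,2r)}|u|^2\,dv_X .
\]
Since $B(x_j,r)\subset B(y_\alpha,2r)$ for $j$ assigned to $\alpha$, the sum
of the traces of the $Q_\alpha$ is at most $d_p\mathfrak t$. Let
$G_\alpha\subset U_\alpha$ be spanned by the eigenvectors of $Q_\alpha$ with
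eigenvalue at most $\eta^2$, and put $G=\bigoplus_\alpha G_\alpha$. Then
\begin{equation}\label{e4.3}
\dim G\geqslant d_p-\eta^{-2}d_p\mathfrak t .
\end{equation}

\begin{lemma}\label{l4.1}
For $u=\sum_\alpha u_\alpha\in G$, put
$\sigma_\alpha=\chi_\alpha u_\alpha\otimes\tau_\alpha^{-m}$ and
$\sigma=\sum_\alpha\sigma_\alpha$. This section of $L^{p-m}\otimes E$
satisfies
\begin{equation}\label{e4.4}
\|\sigma\|^2\geqslant\frac12\|u\|^2,\qquad
\|\dbar\sigma\|^2\leqslant\frac1{9r^2}\|u\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
By the definition of $G_\alpha$, we have
$\|(1-\chi_\alpha)u_\alpha\|\leqslant\eta\|u_\alpha\|$ and
$\|\sigma_\alpha\|^2\geqslant(1-\eta^2)\|u_\alpha\|^2$. If $\alpha,\beta$ are
not neighbours, then $\sigma_\alpha$ and $\sigma_\beta$ have disjoint
supports. If they are distinct neighbours, then $u_\alpha\perp u_\beta$ gives
$|\langle\chi_\alpha u_\alpha,\chi_\beta u_\beta\rangle|
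\leqslant2\eta\|u_\alpha\|\|u_\beta\|$. By \eqref{e4.2},
\[
|\langle\sigma_\alpha,\sigma_\beta\rangle|
=\Big|\int_Xg_{\alpha\beta}^m\,
\langle\chi_\alpha u_\alpha,\chi_\beta u_\beta\rangle\,dv_X\Big|
\leqslant(2\eta+144\var)\|u_\alpha\|\|u_\beta\| .
\]
Summing, we get
\[
\|\sigma\|^2\geqslant\big(1-\eta^2-\kappa(2\eta+144\var)\big)\|u\|^2
=\big(\tfrac{11}{20}-\eta^2\big)\|u\|^2\geqslant\tfrac12\|u\|^2 .
\]

Since $u_\alpha$ is holomorphic,
$\dbar\sigma_\alpha=(\dbar\chi_\alpha-m\chi_\alpha\theta_\alpha^{0,1})
\otimes u_\alpha\otimes\tau_\alpha^{-m}$. As $d\chi_\alpha$ vanishes on
$B(y_\alpha,2r)$,
\[
\|\dbar\sigma_\alpha\|\leqslant\Big(\frac{2\eta}r+12mr\Big)\|u_\alpha\|
\leqslant\frac{2\eta+12\var}r\|u_\alpha\|
\leqslant\frac1{3\kappa r}\|u_\alpha\| .
\]
Each point lies in at most $\kappa$ of the supports. This proves the second
inequality.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t0.2}}]
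Let $p$ be large. By \eqref{e2.1}, \eqref{e4.1} and \eqref{e4.4},
\[
\|\sigma-P_{p-m}\sigma\|^2\leqslant\frac2{9pr^2}\|u\|^2
\leqslant\frac49\|\sigma\|^2 .
\]
So the linear map $u\mapsto P_{p-m}\sigma$ is injective on $G$, and
$\dim G\leqslant d_{p-m}$. Now \eqref{e4.3}, \eqref{e2.2} and \eqref{e4.1}
give
\[
\mathfrak t\geqslant\eta^2\,\frac{d_p-d_{p-m}}{d_p}
\geqslant\eta^2\,\frac{nm}{2p}\geqslant\frac{n\eta^2\var}{4pr^2}\,.
\]
We take $c_n=n\eta^2\var/4$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The least variance of an orthonormal basis}\label{s5}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The variance is measured from a point of $\R^N$, which need not lie on
$F(X)$. The following lemma moves it to $F(X)$ without loss in the constant.

\begin{lemma}\label{l5.1}
Let $F$ be an embedding, $\lambda=\lambda(F)$ and $0<\var<1$. There is
$r_1>0$ such that for every $z\in\R^N$ one can find $y\in X$ with
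\[
|F(x)-z|^2\geqslant(1-\var)\lambda^2\min\big(\dist(x,y),r_1\big)^2
\qquad\text{for all }x\in X .
\]
\end{lemma}

\begin{proof}
By Taylor's formula there are $r_2,C>0$ such that
$\dist(x,y)\leqslant r_2$ implies two facts. First,
$|F(x)-F(y)|^2\geqslant(1-\frac\var2)\lambda^2\dist(x,y)^2$. Second, the
component of $F(x)-F(y)$ normal to $F(X)$ at $F(y)$ has length at most
$C\dist(x,y)^2$. Choose $b>0$ such that $4Cb\leqslant\var\lambda^2$ and such
that $|F(x)-F(y)|\geqslant2b$ whenever $\dist(x,y)\geqslant r_2$.

Let $F(y)$ be a point of $F(X)$ nearest to $z$. Then $w=z-F(y)$ is normal to
$F(X)$. If $|w|\geqslant b$ or $\dist(x,y)\geqslant r_2$, then
$|F(x)-z|\geqslant b$. Otherwise
\[
|F(x)-z|^2\geqslant|F(x)-F(y)|^2-2Cb\dist(x,y)^2
\geqslant(1-\var)\lambda^2\dist(x,y)^2 .
\]
Thus $r_1=b/\lambda$ has the required property.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t0.1}}]
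The estimate for $V_p(F)-\Delta_p(F)$ is contained in Lemma \ref{l2.1}.

For the upper bound we apply Corollary \ref{c1.2} to $H_p$, with $b$ the
squared diameter of $F(X)$ and $a=2\cN(H_p)$. By \eqref{e2.5},
$a/d_p=e(F)/(2\pi p)+O(p^{-2})$. We obtain a basis $\{s_j\}$ and points $x_j$
with
\begin{equation}\label{e5.1}
V_p(F)\leqslant\frac1{d_p}\sum_j\int_X|F-F(x_j)|^2|s_j|^2\,dv_X
\leqslant\frac{e(F)}{2\pi}\,\frac{\log p}p+O\Big(\frac1p\Big).
\end{equation}

For the lower bound, let $\{s_j\}$ be any orthonormal basis. Apply Lemma
\ref{l5.1} to the point $z$ which realizes $\Var_F(s_j)$, and call $x_j$ the
resulting point of $X$. Then
\[
\Var_F(s_j)\geqslant(1-\var)\lambda(F)^2\int_X
\min\big(\dist(x,x_j),r_1\big)^2|s_j(x)|^2\,dv_X(x).
\]
We sum over $j$, use Proposition \ref{p3.3} and let $\var\to0$.

If $F$ is isometric, then $\lambda(F)=1$ and $e(F)=2n$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{c0.3}}]
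Fix an embedding $F$, so that $\dist(x,y)\leqslant C|F(x)-F(y)|$. For $t=2$,
the upper bound follows from \eqref{e5.1}, and the lower bound from
Proposition \ref{p3.3}. For $t<2$, the lower bound follows from \eqref{e0.3}
with $r=p^{-1/2}$. For the upper bound we take $\varphi(u)=u^{t/2}$ in
Theorem \ref{t0.4}. By \eqref{e2.5},
\[
\frac1{d_p}\sum_{k=1}^{d_p}\Big(\frac{2\cN(H_p)}k\Big)^{t/2}
\leqslant\frac2{2-t}\Big(\frac{2\cN(H_p)}{d_p}\Big)^{t/2}=O(p^{-t/2}).
\qedhere
\]
\end{proof}

\begin{rem}
Let $(X,\omega)$ be only a compact symplectic manifold with a prequantum line
bundle, and let $H_p$ be the kernel of the spin$^c$ Dirac operator. By
\cite{MM02} and the index theorem, \eqref{e2.2} holds, and so does
\eqref{e2.1} with the Dirac operator in place of $\dbar$. Apart from these two
facts, Section \ref{s4} uses the operator only through the Leibniz rule.
Moreover \eqref{e2.1}, applied to $f_as$ with $s\in H_p$, gives
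$\cN(H_p)=O(d_p/p)$. Hence Theorem \ref{t0.2} and Corollary \ref{c0.3} hold in
this setting too. The lower bound for $t=2$ is then obtained by integrating
\eqref{e0.3} against $2r\,dr$.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Almost commuting matrices}\label{s6}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first realize almost commuting matrices, up to a small error, as
compressions of multiplication operators. Theorem \ref{t0.4} then applies.

\begin{lemma}\label{l6.1}
Let $A_1,\dots,A_N\in\End(\C^d)$ be self-adjoint, with $\|A_a\|\leqslant1$ and
$\|[A_a,A_b]\|_2\leqslant\delta$. For $x\in\R^N$ put
$f_a(x)=\max(-1,\min(1,x_a))$. There is an isometry
$W:\C^d\to L^2(\R^N,\C^d)$ such that
\begin{equation}\label{e6.1}
\|f_aW-WA_a\|_{\HS}^2\leqslant2N\delta\,d\qquad\text{for all }a .
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma^2=N\delta/2$ and $g(t)=(2\pi\sigma^2)^{-1/4}e^{-t^2/(4\sigma^2)}$.
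Then
\[
\int_\R g^2=1,\qquad\int_\R t^2g^2=\sigma^2,\qquad
\int_\R(g')^2=\frac1{4\sigma^2}\,.
\]
Put $g_a=g(A_a-x_a)$ and $(Wu)(x)=g_N\cdots g_1u$. Each $g_a$ is self-adjoint
and $\int g_a^2\,dx_a=\Id$. Hence $W$ is an isometry. For the same reason,
every matrix valued function $Y$ of $x_b$ satisfies
\begin{equation}\label{e6.2}
\int_{\R^N}\|g_N\cdots g_{b+1}Y(x_b)\,g_{b-1}\cdots g_1\|_{\HS}^2\,dx
=\int_\R\|Y(x_b)\|_{\HS}^2\,dx_b .
\end{equation}
Moving $A_a$ to the left, we get
\begin{align*}
g_N\cdots g_1(A_a-x_a)={}&g_N\cdots g_{a+1}\,g_a(A_a-x_a)\,g_{a-1}\cdots g_1\\
&+\sum_{b<a}g_N\cdots g_{b+1}\,[g_b,A_a]\,g_{b-1}\cdots g_1 .
\end{align*}
For $Y=g_a(A_a-x_a)$, the integral \eqref{e6.2} equals $\sigma^2d$. For
$Y=[g_b,A_a]$ we compute in an eigenbasis of $A_b$, with eigenvalues $\mu_i$.
The integral is then
\[
\sum_{i,l}|(A_a)_{il}|^2\int_\R\big(g(\mu_i-t)-g(\mu_l-t)\big)^2dt
\leqslant\sum_{i,l}|(A_a)_{il}|^2\frac{(\mu_i-\mu_l)^2}{4\sigma^2}
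\leqslant\frac{\delta^2d}{4\sigma^2}\,.
\]
Therefore
$\|x_aW-WA_a\|_{\HS}\leqslant\big(\sigma+\frac{N\delta}{2\sigma}\big)\sqrt d
=2\sigma\sqrt d$. Finally, $|f_a(x)-\mu|\leqslant|x_a-\mu|$ for
$\mu\in[-1,1]$. Computing in an eigenbasis of $A_a$, we see that replacing
$x_a$ by $f_a$ does not increase this norm.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t0.5}}]
(i) Let $H=W(\C^d)$, with orthogonal projection $P$, and let
$F=(f_1,\dots,f_N)$ be as in Lemma \ref{l6.1}. Since
$(\Id-P)f_aW=(\Id-P)(f_aW-WA_a)$, we have $\cN(H)\leqslant2N^2\delta d$. Apply
Corollary \ref{c1.2} with $a=4N^2\delta d$ and $b=4N$. Write the resulting
basis as $s_j=We_j$, and define $D_ae_j=f_a(y_j)e_j$. The $D_a$ are commuting
self-adjoint contractions, and
\[
\sum_a\|f_aW-WD_a\|_{\HS}^2\leqslant
4N^2\delta d\,\Big(1+\log^+\frac1{N\delta}\Big).
\]
As $W$ is an isometry,
$\|A_a-D_a\|_{\HS}\leqslant\|WA_a-f_aW\|_{\HS}+\|f_aW-WD_a\|_{\HS}$. Together
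with \eqref{e6.1}, this gives \eqref{e0.6}.

Now let the $A_a$ be unitary. The norm $\|[A_a,A_b]\|_2$ does not change if
either matrix is replaced by its adjoint. So the $2N$ real and imaginary
parts of the $A_a$ satisfy the preceding hypotheses. We obtain an orthonormal
basis $\{e_j\}$ and matrices $D_a'$, diagonal in this basis, with
\[
\sum_a\|A_a-D_a'\|_2^2\leqslant48N^2\delta\Big(1+\log^+\frac1{N\delta}\Big).
\]
Let $D_a$ be obtained from $D_a'$ by moving each diagonal entry to a nearest
point of the unit circle. Then
$\|(D_a-D_a')e_j\|=\big|1-\|D_a'e_j\|\big|\leqslant\|(A_a-D_a')e_j\|$. Hence
$\|A_a-D_a\|_2\leqslant2\|A_a-D_a'\|_2$, which proves the unitary case.

\smallskip
(ii) Take $X=\C\mathbb P^1$, $L=\mathscr O(1)$, $E=\C$, and let $F$ embed $X$
as the unit sphere of $\R^3$. The operators $A_a=T_{f_a,p}$ are self-adjoint
contractions, and $\|[A_a,A_b]\|\leqslant C/p$ by \eqref{e2.4}. By Theorem
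\ref{t0.1}, $\Delta_p(F)\geqslant c\,(\log p)/p$ for large $p$. It suffices to
take $p=\lceil C/\delta\rceil$.

For unitary matrices, take the torus
$X=\C/(\mathbb Z+\sqrt{-1}\,\mathbb Z)$ with $\omega=dx_1\wedge dx_2$, and let
$u_a=e^{2\pi\sqrt{-1}x_a}$ for $a=1,2$. By \eqref{e2.4},
$T_{u_a,p}^*T_{u_a,p}=\Id+O(1/p)$. So the unitary factor $A_a$ in the polar
decomposition of $T_{u_a,p}$ satisfies $\|A_a-T_{u_a,p}\|=O(1/p)$, and
$\|[A_1,A_2]\|\leqslant C/p$. The real and imaginary parts of $u_1,u_2$ form
an embedding $F:X\to\R^4$. If $D_1,D_2$ are commuting unitaries, their real
and imaginary parts are four commuting self-adjoint operators. Therefore
\[
\sum_a\|A_a-D_a\|_2^2\geqslant\frac12\sum_a\|T_{u_a,p}-D_a\|_2^2-O(p^{-2})
\geqslant\frac12\Delta_p(F)-O(p^{-2}).
\]
We conclude as before by Theorem \ref{t0.1}.
\end{proof}

\end{document}
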